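\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\p{{\mathbb P}}
\newcommand\cO{{\mathcal O}}
\newcommand\cC{{\mathcal C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

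\title{Components of automorphism groups of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimensions in which the automorphism group of a normal complex affine variety always has a finitely generated group of connected components. For a surface, this group is virtually $\Z^r$, unless the surface is a torus or a cubic of Markov type, in which case it is virtually free of finite rank. For a Gizatullin surface it is finite. In every dimension $\geq 3$, we construct a smooth rational affine variety whose automorphism group is free of infinite rank, and another one that has a discrete automorphism group and infinitely many real forms.

\medskip
\noindent\textbf{Keywords.} Affine surfaces, automorphism groups, finite generation, completions, real forms

\noindent\textbf{MSC.} 14J50; 14R20; 14R25; 14E07
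\end{abstract}

\tableofcontents

\section{Introduction}

All varieties are defined over $\C$. Let $X$ be an irreducible variety. A \emph{family of automorphisms} of $X$, parametrized by a variety $T$, is a morphism $T \times X \to X$ that gives an automorphism for each $t \in T$. The automorphisms that occur together with the identity in a family with connected base form a normal subgroup $\Aut^\circ(X)$ of $\Aut(X)$, see \cite{Ram64}. If $X$ is projective, this is the identity component of the automorphism group scheme. If $X$ is affine, it is the identity component of the ind-group $\Aut(X)$, see \cite{FK18}. We write
$$\pi_0\Aut(X) = \Aut(X)/\Aut^\circ(X)$$
and call $\Aut(X)$ \emph{discrete} if $\Aut^\circ(X)$ is trivial. The following question goes back, for projective varieties, at least to B.~Mazur \cite{Maz93}.

\begin{question}\label{Q}
Is the group $\pi_0\Aut(X)$ finitely generated?
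\end{question}

For projective varieties the answer is negative. The first counterexample, of dimension $6$, is due to J.~Lesieutre \cite{Les18}. It was followed by a surface \cite{DO19} and recently by a rational surface \cite{DOYZ26}. The automorphism groups in these examples preserve no polarization, so they do not lift to affine cones.

We answer Question~\ref{Q} for normal affine varieties, where to our knowledge it was open in every dimension $\geq 2$. The identity component is better understood: A.~Perepechko and M.~Zaidenberg \cite{PZ26} proved that for a normal affine surface it is a torus if the surface has no non-trivial action of the additive group $\mathbb{G}_a$, and is infinite-dimensional otherwise. The normality assumption was removed in \cite{BP26}. The group of components can be infinite, for instance for the torus $(\C^*)^2$ and, by \cite{ElH74}, for the \emph{cubics of Markov type}
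\begin{equation}\label{eq:markov}
x^2+y^2+z^2+xyz+ax+by+cz+d=0, \qquad a,b,c,d \in \C.
\end{equation}

By an \emph{$\A^1$-fibration} we always mean a surjective morphism onto a smooth \emph{affine} curve whose general fiber is $\A^1$, and we identify two fibrations with the same general fibers. A normal affine surface has an $\A^1$-fibration if and only if it has a non-trivial $\mathbb{G}_a$-action. We call it a \emph{Gizatullin surface} if it has at least two. The automorphism groups of these surfaces can be enormous. J.~Blanc and A.~Dubouloz \cite{BD15} found examples in which the quotient of $\Aut(X)$ by the subgroup generated by all algebraic subgroups contains a free group of uncountable rank. Our first result shows that, up to finite index, all of this takes place inside the identity component.

\begin{theorem}\label{Thm:Giz}
If $X$ is a Gizatullin surface, then $\pi_0\Aut(X)$ is finite.
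\end{theorem}

The proof does not use generators of $\Aut(X)$. We arrange the completions of $X$ into an increasing sequence of irreducible families and compare the Stein factorizations of their maps to a Hilbert scheme (Proposition~\ref{Prop:key}). Combined with a study of the boundary, the same method covers all normal affine surfaces.

\begin{theorem}\label{Thm:surfaces}
Let $X$ be a normal affine surface. Then exactly one of the following holds.
\begin{enumerate}
\item[$(i)$] $\pi_0\Aut(X)$ has a subgroup of finite index isomorphic to $\Z^r$, for some $r \geq 0$.
\item[$(ii)$] $X$ is isomorphic to $(\C^*)^2$ or to a cubic of Markov type, and $\pi_0\Aut(X)$ has a subgroup of finite index that is free of finite rank $\geq 2$.
\end{enumerate}
In particular, $\pi_0\Aut(X)$ is finitely presented.
\end{theorem}

The rank $r$ is unbounded (Remark~\ref{Rem:rank}), and normality cannot be dropped (Remark~\ref{Rem:nonnormal}). The surfaces in $(ii)$ also play a special role in the dynamical study of affine surfaces, see \cite{Abb23}.

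A \emph{real form} of $X$ is a real variety whose complexification is isomorphic to $X$. Affine varieties with infinitely many real forms were constructed in \cite{DFM21} in dimension $\geq 4$ and in \cite{Bot21} in dimension $2$. For surfaces, Theorem~\ref{Thm:surfaces} shows that this requires an additive group action.

\begin{corollary}\label{Cor:real}
A normal affine surface without non-trivial $\mathbb{G}_a$-action has only finitely many real forms, up to isomorphism.
\end{corollary}

Neither Theorem~\ref{Thm:surfaces} nor Corollary~\ref{Cor:real} extends to higher dimensions.

\begin{theorem}\label{Thm:counter}
For each $n \geq 3$ there exist smooth rational affine varieties $X$ and $X'$ of dimension $n$ with discrete automorphism groups, such that
\begin{enumerate}
\item[$(i)$] $\Aut(X)$ is a free group of countably infinite rank;
\item[$(ii)$] $X'$ has infinitely many pairwise non-isomorphic real forms.
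\end{enumerate}
\end{theorem}

For normal affine curves the group of components is finite. Hence Question~\ref{Q} has a positive answer for all normal affine varieties of dimension $n$ if and only if $n \leq 2$. The varieties of Theorem~\ref{Thm:counter} are given by explicit equations in Section~\ref{sec:counter}. As in \cite{Les18} and \cite{DO19}, the automorphism group arises as the stabilizer of a jet in a larger group.

\section{Preliminaries}

The members of a family of automorphisms with connected base all lie in one coset of $\Aut^\circ(X)$. An irreducible complex variety is not a countable union of proper closed subsets, so $\Aut(X)$ is discrete whenever it is countable. We will reach case $(i)$ of Theorem~\ref{Thm:surfaces} through the following observation.

\begin{lemma}\label{Lem:group}
Let $G_1 \subset \Aut(X)$ be a subgroup of finite index and $G_2$ a normal subgroup of $G_1$. Suppose that $G_2$ has finite image in $\pi_0\Aut(X)$ and that $G_1/G_2$ is finitely generated and virtually abelian. Then $\pi_0\Aut(X)$ is virtually $\Z^r$ for some $r \geq 0$.
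\end{lemma}

\begin{proof}
Some subgroup $\Pi$ of finite index in $\pi_0\Aut(X)$ has a finite normal subgroup $N$ with $\Pi/N$ finitely generated and abelian. Passing to the centralizer of $N$, we may assume that $N$ is central. Then $[g^{|N|},h]=[g,h]^{|N|}=1$ for all $g,h \in \Pi$, so the center of $\Pi$ has finite index.
\end{proof}

From here until the end of Section~\ref{sec:cycles}, $X$ denotes a normal affine surface.

\begin{definition}
A \emph{completion} of $X$ is an open embedding $j \colon X \hookrightarrow Y$ into a normal projective surface, such that the \emph{boundary} $B = Y \setminus j(X)$ is a simple normal crossing curve in the smooth locus of $Y$. We denote it by $(Y,B)$ or by $Y$. Two completions are \emph{equal} if the identity of $X$ extends to an isomorphism between them. A \emph{marking} is a numbering of the components of $B$.
\end{definition}

We identify each component of $B$ with its valuation on $\C(X)$, and we call the valuations arising from all completions \emph{boundary divisors}. An automorphism $g$ acts on completions, marked or not, by replacing $j$ with $j \circ g^{-1}$, and it acts compatibly on boundary divisors. We use the following standard facts.
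\begin{enumerate}
\item[$(a)$] Any two completions are dominated by a third one, obtained from each of them by successive blow-ups of boundary points.
\item[$(b)$] The curve $B$ is connected and is the support of an effective ample divisor \cite{Goo69}.
\item[$(c)$] A smooth rational curve $F$ with $F^2=0$ in the smooth locus of a normal projective surface is a fiber of a $\p^1$-fibration. We call such a curve a \emph{$0$-curve}. If a $0$-curve $F \subset B$ meets the rest of $B$ in exactly one point, this fibration restricts to an $\A^1$-fibration of $X$.
\end{enumerate}

Let $F \subset B$ be a $0$-curve and $p \in F$. The \emph{elementary transformation of $F$ at $p$} is the blow-up of $p$ followed by the contraction of the strict transform of $F$. The exceptional curve becomes a $0$-curve, which we again call $F$. The result is a completion if $F$ meets the rest of $B$ in one point, or in two points one of which is $p$. A neighbor of $F$ loses $1$ in self-intersection if it passes through $p$, and gains $1$ if it meets $F$ elsewhere. The inverse is the elementary transformation at the image of the contracted curve.

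\begin{lemma}\label{Lem:equal}
Let $Y$ and $Y'$ be completions of $X$. Suppose that each boundary divisor that lies on only one of them has self-intersection $\leq -2$ there. Then $Y=Y'$.
\end{lemma}

\begin{proof}
Suppose that the map $Y \dashrightarrow Y'$ induced by $\id_X$ is not a morphism, and resolve it by successively blowing up points of indeterminacy. The last exceptional curve is a $(-1)$-curve that is not contracted in $Y'$. Its image is a boundary component of $Y'$ with self-intersection $\geq -1$ that does not lie on $Y$, a contradiction. The same argument applies to the inverse map.
\end{proof}

\section{Surfaces with an $\A^1$-fibration}

\subsection{Families of completions}

\begin{definition}
Let $T$ be a smooth irreducible affine variety. A \emph{family of completions} over $T$ is a flat projective morphism $\mathcal{Y} \to T$ together with an open embedding $X \times T \hookrightarrow \mathcal{Y}$ over $T$, with the following properties. The morphism is smooth along the complement of $X \times T$, this complement is a relative simple normal crossing divisor $\mathcal{B}_1+\dots+\mathcal{B}_r$, and each fiber $Y_t$ is a marked completion of $X$ whose boundary components are the fibers of the $\mathcal{B}_i$.

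A set $\cC$ of marked completions is \emph{ind-irreducible} if there are families over $T_1,T_2,\ldots$ and morphisms $\iota_m \colon T_m \to T_{m+1}$ such that
\begin{enumerate}
\item[$(i)$] $Y_{\iota_m(t)}=Y_t$ as marked completions, for all $m$ and all $t \in T_m$;
\item[$(ii)$] $\cC$ is the set of all fibers of these families.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lem:Stein}
Let $P' \to P \to L$ be morphisms of irreducible varieties, where $P$ is normal and $P' \to L$ is dominant. Then for all $y$ in a dense open subset of $L$, the fiber $P'_y$ is non-empty and its image meets every connected component of the fiber $P_y$.
\end{lemma}

\begin{proof}
Let $L' \to L$ be the normalization of $L$ in the algebraic closure of $\C(L)$ in $\C(P)$. This morphism is finite, and $P \to L$ factors through it because $P$ is normal. The generic fiber of $P \to L'$ is geometrically irreducible, and $P' \to L'$ is dominant for dimension reasons. Hence there is a dense open subset $V \subset L'$, contained in the image of $P'$, over which the fibers of $P$ are irreducible. Every $y \in L$ outside the image of $L' \setminus V$ has the required property.
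\end{proof}

We need the boundedness of polarized surfaces, in the following form.

\begin{thm}[{\cite[Theorem~2.1.2]{Kol85}}]\label{Thm:Kollar}
Normal projective surfaces $Y$ with an ample Cartier divisor $H$ and a fixed Hilbert polynomial $\chi(Y,\cO_Y(kH))$ form a bounded family. In particular, there is an integer $k>0$, depending only on this polynomial, such that $kH$ is very ample and has no higher cohomology.
\end{thm}

\begin{proposition}\label{Prop:key}
Let $\cC$ be an ind-irreducible set of marked completions of $X$, and let $G \subset \Aut(X)$ be a subgroup that preserves $\cC$. Then the image of $G$ in $\pi_0\Aut(X)$ is finite.
\end{proposition}

\begin{proof}
All members of $\cC$ have the same intersection numbers $B_i \cdot B_j$. Choose positive integers $h_i$ such that $H=\sum h_iB_i$ is ample on one member. On every member, $H$ is then positive on each $B_i$. It is also positive on all other curves, since $X$ contains no complete curve. So $H$ is ample on every member by the Nakai--Moishezon criterion, and by flatness its Hilbert polynomial is always the same. By Theorem~\ref{Thm:Kollar} we may replace $H$ by a multiple that is very ample without higher cohomology on all members at once.

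The spaces $V_t=H^0(Y_t,\cO(H)) \subset \cO(X)$ now have the same dimension $N+1$ for all $m$ and all $t \in T_m$. By cohomology and base change, they form a vector bundle on $T_m$, which is a subbundle of $T_m \times W_m$ for some finite-dimensional subspace $W_m \subset \cO(X)$. Let
$$P_m=\{(t,f_0,\ldots,f_N) \mid t \in T_m \text{ and } f_0,\ldots,f_N \text{ is a basis of } V_t\}$$
be its frame bundle. This variety is smooth and irreducible, and $\iota_m$ induces a morphism $P_m \to P_{m+1}$. A point $p \in P_m$ gives an embedding of $Y_t$ into $\p^N$, whose restriction to $X$ is $\varphi_p=[f_0:\ldots:f_N]$. Recording the images of $Y_t$ and of its boundary, we obtain compatible morphisms
$$\mu_m \colon P_m \longrightarrow \mathcal{H},$$
where $\mathcal{H}$ is a product of two Hilbert schemes of $\p^N$ with fixed Hilbert polynomials. The closures of the sets $\mu_m(P_m)$ form an increasing sequence of irreducible closed subsets of $\mathcal{H}$. As $\mathcal{H}$ has finite dimension, this sequence is eventually constant. After omitting finitely many families, we may assume that all $P_m$ dominate the same subvariety $L \subset \mathcal{H}$.

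We apply Lemma~\ref{Lem:Stein} to $P_1 \to P_m \to L$ for each $m$, and choose a point $y \in L$ that lies in all of the resulting open sets. It corresponds to a pair $(Z,D)$ in $\p^N$. Put $\Phi_m=\mu_m^{-1}(y)$ and fix $p_0 \in \Phi_1$. For each $p \in \Phi_m$ the map $\varphi_p$ is an isomorphism $X \to Z \setminus D$, so
$$g_p=\varphi_{p_0}^{-1} \circ \varphi_p, \qquad p \in \Phi_m,$$
is a family of automorphisms of $X$. Every connected component of $\Phi_m$ meets the image of $\Phi_1$. Hence the automorphisms $g_p$, for all $m$ together, lie in at most as many cosets of $\Aut^\circ(X)$ as $\Phi_1$ has connected components.

It remains to see that each $g \in G$ is among them. Write $p_0=(t_0,f_0,\ldots,f_N)$. The marked completion $g^{-1} \cdot Y_{t_0}$ belongs to $\cC$, so it equals $Y_t$ for some $m$ and some $t \in T_m$. Then $p=(t,f_0 \circ g,\ldots,f_N \circ g)$ is a point of $P_m$ with $\varphi_p=\varphi_{p_0} \circ g$. Thus $p \in \Phi_m$ and $g_p=g$.
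\end{proof}

Taking each $T_m$ to be a point, we see in particular that the stabilizer of a completion has finite image in $\pi_0\Aut(X)$.

\begin{definition}
Let $F \subset B$ be a $0$-curve that meets the rest of $B$ in exactly one point, lying on a component $C$. A \emph{modification of depth $d$} of $F$ consists of $d$ elementary transformations of $F$ at $F \cap C$, followed by $d$ elementary transformations at points of $F \setminus C$.
\end{definition}

Such a modification preserves the self-intersection numbers and the marking of the boundary. A modification of depth $d$ is also one of depth $d+1$, since we can insert a transformation and its inverse in the middle. In particular, the identity is a modification of any depth.

Elementary transformations can be performed in families: one blows up a section and contracts a family of $(-1)$-curves by the relative form of Castelnuovo's criterion. Both steps commute with base change.

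\begin{lemma}\label{Lem:modfamily}
Consider a family of completions over $T$ with boundary components $F$ and $C$ as above, and let $d \geq 0$. There are a family over some $T'$ and a morphism $T' \to T$ such that the completions over $t \in T$ are exactly those obtained from $Y_t$ by a modification of depth $d$ of $F$. Moreover, there is a section $T \to T'$ that corresponds to the identity.
\end{lemma}

\begin{proof}
The first $d$ transformations are centered at the section $F \cap C$. For each of the last $d$ transformations, we replace the current base by the total space of the bundle of affine lines $F \setminus C$, which is again smooth, irreducible and affine, and use the tautological section as center. To obtain the section $T \to T'$, we choose at each of these steps the image of the appropriate contracted curve, so as to undo the first $d$ transformations in reverse order.
\end{proof}

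\subsection{Gizatullin surfaces and the proof of Theorem~\ref{Thm:Giz}}

A completion is \emph{standard} if its boundary is a chain $F,C,E_1,\ldots,E_r$ of smooth rational curves with self-intersections
$$(0,-1,-a_1,\ldots,-a_r), \qquad r \geq 0,\ a_i \geq 2.$$
We mark it in this order. The \emph{reversion} at a point $p \in F \setminus C$ is the composition
$$(0,-1,-a_1,\ldots,-a_r) \dashrightarrow (0,0,-a_1,\ldots,-a_r) \dashrightarrow (-a_1,\ldots,-a_r,0,0) \dashrightarrow (-a_1,\ldots,-a_r,-1,0).$$
The first map is the elementary transformation of $F$ at $p$. The second one moves the two zeros to the right by steps $(0,0,-a) \dashrightarrow (-a,0,0)$, each consisting of $a$ elementary transformations of the middle curve at its left node. The third one is the elementary transformation of the last curve at its node. The result is a standard completion, read from right to left. The only parameter is the point $p$, and the inverse of a reversion is a reversion.

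\begin{thm}\label{Thm:BD}
Let $X$ be a Gizatullin surface.
\begin{enumerate}
\item[$(i)$] {\rm(\cite{Giz71}, \cite{GD75}, \cite{Dub04})} $X$ has a standard completion.
\item[$(ii)$] {\rm(\cite[Theorem~3.0.2 and Sections~2.2, 2.3]{BD11})} Any two standard completions of $X$ are joined by a finite sequence of reversions and modifications of $F$.
\end{enumerate}
\end{thm}

In \cite{BD11}, standard completions are called $1$-standard pairs and the modifications are called fibered modifications.

\begin{proof}[Proof of Theorem~\ref{Thm:Giz}]
Call two standard completions equivalent if they are joined by a sequence as in Theorem~\ref{Thm:BD} that contains an even number of reversions. This equivalence relation is $\Aut(X)$-invariant and has at most two classes. Let $\cC$ be the class of a standard completion $Y$. Its stabilizer has index at most $2$ in $\Aut(X)$, so by Proposition~\ref{Prop:key} it suffices to show that $\cC$ is ind-irreducible.

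Given a family of standard completions over $T$, all reversions of its members form a family over the total space of the bundle $F \setminus C$. Let $T_1$ be a point, with fiber $Y$. We obtain the family over $T_{m+1}$ from the one over $T_m$ by taking, in turn, all modifications of depth $m$, all reversions, all modifications of depth $m$, and all reversions.

To define $\iota_m$, we use the identity for both modifications. For the first reversion we use any section of $F \setminus C$ over $T_m$; one exists because a bundle of affine lines over an affine variety has a section. For the second reversion we use the inverse of the first one. Then $Y_{\iota_m(t)}=Y_t$.

All fibers of these families lie in $\cC$. Conversely, take a sequence that starts at $Y$ and contains an even number of reversions. By inserting identity modifications and pairs of mutually inverse reversions, we can write it as a succession of blocks of the form
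$$\text{(modification, reversion, modification, reversion)}.$$
After putting sufficiently many trivial blocks in front, both modifications in the $m$-th block have depth $m$, for every $m$. The final completion of the sequence is therefore a fiber of one of our families.
\end{proof}

\subsection{Surfaces with a unique $\A^1$-fibration}

\begin{proposition}\label{Prop:unique}
If $X$ has exactly one $\A^1$-fibration, then $\pi_0\Aut(X)$ is virtually $\Z^r$ for some $r \geq 0$.
\end{proposition}

\begin{proof}
Let $q \colon X \to U$ be the fibration, let $\overline{U}=U \cup \{b_1,\ldots,b_s\}$ be the smooth projective model of $U$, and put $K=\C(U)$. The generic fiber of $q$ is $\Spec K[y]$ for some $y \in \C(X)$. By uniqueness of $q$, the group $\Aut(X)$ acts on $U$ and $\overline{U}$.

If $q$ extends to a morphism $Y \to \overline{U}$ on a completion, then exactly one boundary component $C$ is horizontal. It is a section, and as a boundary divisor it does not depend on $Y$. We call $Y$ \emph{adapted} if moreover the fibers $F_i$ over the $b_i$ are irreducible and all boundary components other than $C,F_1,\ldots,F_s$ have self-intersection $\leq -2$. An adapted completion is obtained by successively contracting the vertical $(-1)$-curves of the boundary. These contractions preserve normal crossings, since a $(-1)$-curve in a fiber of a $\p^1$-fibration meets at most two other components of the fiber, and only one if it meets a section.

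Let $Y$ be adapted. Over a neighborhood of $b_i$, it is a trivial $\p^1$-bundle with section at infinity $C$ and fiber coordinate $(y-f)/a$, for some $f \in K$ and $a \in K^*$. The \emph{disc} $f+a\,\cO_{\overline{U},b_i} \subset K$ is independent of the trivialization and determines the boundary divisor $F_i$. Put $k_i(Y)=\ord_{b_i}(a)$, and let $u$ be a uniformizer at $b_i$. The elementary transformation at $F_i \cap C$ replaces $(f,a)$ by $(f,a/u)$. The one at the point of $F_i \setminus C$ with coordinate $\lambda \in \C$ replaces $(f,a)$ by $(f+\lambda a,ua)$. So the first one passes to the next larger disc, and the second one to an arbitrary next smaller disc.

Now let $Y'$ be another adapted completion. Any two discs lie in a common larger one. We can therefore transform $Y$ into an adapted completion with the same discs as $Y'$, and this completion equals $Y'$ by Lemma~\ref{Lem:equal}. This has two consequences. First, the boundary divisors of $Y$ other than the $F_i$ do not depend on $Y$. Second, if $k_i(Y')=k_i(Y)$ for all $i$, then $Y'$ is obtained from $Y$ by one modification of each $F_i$. Let $\cC$ be the set of these $Y'$, with the markings induced by a marking of $Y$. It is ind-irreducible: start with $Y$ over a point, and pass from $T_m$ to $T_{m+1}$ by applying Lemma~\ref{Lem:modfamily} with $d=m$ to each $F_i$.

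Let $G_1 \subset \Aut(X)$ be the subgroup of finite index that fixes each $b_i$ and each boundary divisor of $Y$ other than the $F_i$. For $g \in G_1$, write $g^*y=a_gy+f_g$ with $a_g \in K^*$ and $f_g \in K$. Then $g \mapsto (\ord_{b_i}(a_g))_i$ is a homomorphism $G_1 \to \Z^s$. Its kernel preserves the numbers $k_i$, and hence preserves $\cC$. We conclude by Proposition~\ref{Prop:key} and Lemma~\ref{Lem:group}.
\end{proof}

\section{Varieties without additive group actions}

\subsection{The skeleton of the boundary}

The first two lemmas belong to the classical calculus of boundary graphs, see \cite{FKZ07} and \cite{PZ26}. We prove them in the form that we need.

Let $v$ be a boundary component of a completion $(Y,B)$. A \emph{branch at $v$} is a connected component of the union of the other components of $B$. It is \emph{contractible} if it is the exceptional locus of a morphism from $Y$ to another completion. In that case it is a tree of rational curves that meets $v$ once. Let $\beta(v)$ be the number of points of $v$ that lie on non-contractible branches. A blow-up either creates a contractible branch at $v$, or replaces a branch by its total transform, which is contractible if and only if the original branch is. So $\beta(v)$ depends only on the boundary divisor $v$.

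\begin{definition}
A boundary divisor $v$ is \emph{essential} if it has positive genus or $\beta(v) \geq 3$. The \emph{skeleton} $\Sigma(Y)$ is the graph obtained from the dual graph of $B$ by repeatedly deleting non-essential vertices of valence $\leq 1$. For a non-essential vertex $v$ of $\Sigma(Y)$, we denote by $s(v)$ the self-intersection of $v$ after contracting all contractible branches at $v$.
\end{definition}

\begin{lemma}\label{Lem:skeleton}
Let $Y$ be a completion of $X$.
\begin{enumerate}
\item[$(i)$] Every essential divisor lies on $Y$. In particular, there are only finitely many.
\item[$(ii)$] Each non-essential vertex of $\Sigma(Y)$ has valence $2$ in $\Sigma(Y)$.
\item[$(iii)$] Blowing up a node that corresponds to an edge of $\Sigma(Y)$ subdivides this edge by a vertex with $s=-1$, and lowers $s$ by $1$ at each non-essential end of the edge. Any other blow-up of a boundary point changes neither the skeleton nor $s$.
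\end{enumerate}
\end{lemma}

\begin{proof}
A boundary divisor that does not lie on $Y$ is the exceptional curve of a blow-up of some completion. There it is rational and meets the rest of the boundary at most twice. This proves $(i)$. It follows that contractible branches contain no essential divisor, so they are deleted when we form $\Sigma(Y)$. The valence in $\Sigma(Y)$ of a non-essential vertex $v$ is thus at least $2$ and at most $\beta(v) \leq 2$. This proves $(ii)$, and shows that all other nodes on $v$ lie on contractible branches. Part $(iii)$ follows.
\end{proof}

\begin{lemma}\label{Lem:kernel}
Suppose that $X$ has no $\A^1$-fibration, and let $(Y,B)$ be a completion with the least possible number of boundary components. Then the automorphisms of $X$ that fix every vertex of $\Sigma(Y)$ have finite image in $\pi_0\Aut(X)$. If there is no essential divisor, then $B$ is a cycle of rational curves.
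\end{lemma}

\begin{proof}
By minimality there are no contractible branches, so each non-essential component meets the rest of $B$ at most twice. Hence the components outside $\Sigma(Y)$ form chains of rational curves, each ending in a \emph{tip}, that is, a vertex of valence $\leq 1$. Again by minimality, they contain no $(-1)$-curve.

Suppose that such a chain contains a curve $D$ with $D^2 \geq 0$. Fix a tip of the chain and take $D$ as close to it as possible. We make $D$ a $0$-curve by repeatedly blowing up its node on the side away from the tip, or a general point of $D$ if there is no such node. If $D$ is not yet a tip, elementary transformations of $D$ at that node raise the self-intersection of its neighbor towards the tip to $0$. Repeating this step, we obtain a tip that is a $0$-curve. By $(b)$ it is not the whole boundary, so by $(c)$ it gives an $\A^1$-fibration, a contradiction.

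Thus all components outside $\Sigma(Y)$ have self-intersection $\leq -2$. If $g$ fixes the vertices of $\Sigma(Y)$, then $g \cdot Y=Y$ by Lemma~\ref{Lem:equal}, and the first claim follows from Proposition~\ref{Prop:key}. If there is no essential divisor, then $B$ is a chain or a cycle of rational curves. A chain would be negative definite, which contradicts $(b)$.
\end{proof}

A \emph{string} is a maximal oriented path in $\Sigma(Y)$, without backtracking, whose inner vertices are non-essential. If there is an essential divisor, there are finitely many strings, each is finite with essential ends, and they contain all non-essential vertices of $\Sigma(Y)$. If there is none and $\Sigma(Y)$ is a cycle, a string is a periodic path that is infinite in both directions. By Lemma~\ref{Lem:skeleton} and $(a)$, the strings of different completions correspond to each other by subdivision. The vertices that occur along a given string in the various completions thus form a totally ordered set $S$. Here a divisor is counted once for each passage through it.

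The next lemma describes the integral affine structure on a string. For anticanonical cycles, this structure is the one used in \cite{GHK15}.

\begin{lemma}\label{Lem:develop}
There is a map $e \colon S \to \Z^2$, unique up to $\SL_2(\Z)$, such that on every completion the consecutive vertices $v_i$ of the string satisfy
\begin{equation}\label{eq:develop}
\det\big(e(v_i),e(v_{i+1})\big)=1, \qquad e(v_{i-1})+e(v_{i+1})=-s(v_i)\,e(v_i),
\end{equation}
the second equation being required at inner vertices. Moreover, there is a strictly increasing map $\theta \colon S \to \R$, unique up to adding a multiple of $2\pi$, such that $\theta(v)$ is an argument of $e(v)$ and $0<\theta(v_{i+1})-\theta(v_i)<\pi$.
\end{lemma}

\begin{proof}
On one completion, a solution of \eqref{eq:develop} is determined by two consecutive vectors, which can be any basis of determinant $1$. When the edge between $v_i$ and $v_{i+1}$ is subdivided, we assign $e(v_i)+e(v_{i+1})$ to the new vertex. By Lemma~\ref{Lem:skeleton}, this gives a bijection between the solutions before and after the blow-up. So $e$ is well defined on $S$. The new vector lies strictly between its neighbors, which gives $\theta$.
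\end{proof}

If an automorphism $g$ of $X$ acts on $S$ preserving the order, then by uniqueness
$$e \circ g=\rho(g) \circ e$$
for a unique matrix $\rho(g) \in \SL_2(\Z)$, and $\rho$ is multiplicative. If $\rho(g)=\pm 1$, then $\theta \circ g-\theta$ is a constant multiple of $\pi$. As $\theta$ is injective, this constant determines the action of $g$ on $S$.

\begin{proposition}\label{Prop:essential}
If $X$ has no $\A^1$-fibration and has an essential divisor, then $\pi_0\Aut(X)$ is virtually $\Z^r$ for some $r \geq 0$.
\end{proposition}

\begin{proof}
Let $G_1 \subset \Aut(X)$ be the subgroup of finite index that fixes each essential divisor and each string. For a string with initial vertex $v_0$, the group $\rho(G_1)$ fixes the primitive vector $e(v_0)$, whose stabilizer in $\SL_2(\Z)$ is infinite cyclic. If $\rho(g)=1$, then the constant $\theta \circ g-\theta$ vanishes at $v_0$, so $g$ fixes $S$ pointwise. Taking all strings together, we get a homomorphism from $G_1$ to a free abelian group of finite rank whose kernel fixes all vertices of the skeleton. Now apply Lemmas~\ref{Lem:kernel} and~\ref{Lem:group}.
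\end{proof}

\subsection{Cycles of rational curves and the proof of Theorem~\ref{Thm:surfaces}}\label{sec:cycles}

Suppose that $X$ has a completion $(Y,B)$ whose boundary is a cycle of rational curves, and fix an orientation. Let $\tau \colon S \to S$ be the shift by one turn, and let $M=\rho(\tau)$, so that $e \circ \tau=M \circ e$. An automorphism of $X$ that preserves the orientation acts on the cyclically ordered set $S/\langle\tau\rangle$. This action lifts to an order-preserving bijection of $S$ that commutes with $\tau$ and is unique up to powers of $\tau$.

\begin{proposition}\label{Prop:cycle}
If $M \neq \pm 1$, then $\pi_0\Aut(X)$ is virtually $\Z^r$ for some $r \geq 0$. If $M=\pm 1$, then $X$ is isomorphic to $(\C^*)^2$ or to a cubic of Markov type.
\end{proposition}

\begin{proof}
Suppose first that $M \neq \pm 1$. Let $G_1$ be the group of orientation-preserving automorphisms and $\widehat{G}$ the group of all their lifts to $S$. The image of $\widehat{G}$ in $\PSL_2(\Z) \simeq \Z/2 * \Z/3$ centralizes a non-trivial element and is therefore cyclic. The kernel embeds into $\pi\Z$ via $g \mapsto \theta \circ g-\theta$. Hence $\widehat{G}$ is finitely generated and virtually abelian, and so is $\widehat{G}/\langle\tau\rangle$. The kernel of $G_1 \to \widehat{G}/\langle\tau\rangle$ fixes all components of $B$, so it stabilizes $Y$ by Lemma~\ref{Lem:equal}. The first claim follows from Proposition~\ref{Prop:key} and Lemma~\ref{Lem:group}.

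Suppose now that $M=\pm 1$. Then $\theta \circ \tau=\theta+k\pi$ for some $k \geq 1$. Every primitive vector in the cone spanned by a basis of $\Z^2$ is reached by repeatedly inserting sums of neighbors. So every argument of a primitive vector is a value of $\theta$.

Take any $\tau$-invariant sequence in $S$, with at least three orbits, whose consecutive vectors have determinant $1$ and whose consecutive arguments differ by a number in $(0,\pi)$. We claim that it is the boundary cycle of a completion. Indeed, by blowing up nodes of $B$ we obtain a cycle that contains the sequence. Each unimodular subdivision of a unimodular plane cone arises by inserting sums of neighbors, so the superfluous curves can be removed by successive contractions of $(-1)$-curves. This proves the claim.

If $k \geq 2$, we choose the arguments in $\frac{\pi}{2}\Z$ and get a completion $Y$ whose boundary is a cycle $D_1,\ldots,D_{2k}$ of $0$-curves. The curve $D_3$ is disjoint from $D_1$, so it is the support of a fiber of the fibration defined by $D_1$. Hence $D_4$, which meets $D_3$, also meets $D_1$, and $k=2$. The fibrations defined by $D_1$ and $D_2$ have rational sections, and $D_1 \cdot D_2=1$. They give a birational morphism $Y \to \p^1 \times \p^1$ that restricts to a proper morphism $X \to (\C^*)^2$. Since $X$ is affine, this morphism is finite and thus an isomorphism.

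If $k=1$, we choose the vectors $(1,0),(1,1),(0,1)$ and their negatives. This gives a completion whose boundary $B=D_1+D_2+D_3$ is a triangle of $(-1)$-curves. As $B \cdot D_i=1$, the divisor $B$ is ample and $B^2=3$. The divisor $D_2+D_3$ is a fiber of a $\p^1$-fibration whose base is dominated by $D_1$. So $Y$ is a normal rational surface, and $H^1(Y,\cO_Y)=0$.

The line bundle $\cO_B(B)$ has degree $1$ on each component and embeds $B$ as a triangle of lines in $\p^2$. Its section ring is therefore $\C[x,y,z]/(xyz)$. The restriction map from $\bigoplus_m H^0(Y,\cO_Y(mB))$ to this ring is surjective in degree $1$, hence in all degrees, and its kernel is generated by an equation $w$ of $B$. It follows that $Y$ is a cubic surface $xyz+w\,Q(x,y,z,w)=0$ in $\p^3$. Since $Y$ is smooth at the three nodes of $B$, the monomials $x^2,y^2,z^2$ occur in $Q$. In the chart $w=1$, a translation removes the monomials $xy,yz,xz$, and a rescaling gives equation~\eqref{eq:markov}.
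\end{proof}

For a cubic of Markov type, let $\Gamma$ be the group generated by the involution
$$\sigma_x \colon (x,y,z) \mapsto (-x-yz-a,\,y,\,z)$$
and its analogues $\sigma_y,\sigma_z$. Let $A$ be the group of order $24$ generated by the permutations of the coordinates and the changes of two signs. The following result is due to M.~H.~\`El'-Huti \cite{ElH74}. We include a proof because the homomorphism $\rho$ is used again below.

\begin{proposition}\label{Prop:cubic}
Let $X$ be a cubic of Markov type. Then $\Gamma \simeq \Z/2*\Z/2*\Z/2$, and each automorphism of $X$ is uniquely of the form $\gamma \circ \alpha$, where $\gamma \in \Gamma$ and $\alpha \in A$ preserves $X$. Moreover, there is a homomorphism $\rho \colon \Aut(X) \to \PGL_2(\Z)$ with finite kernel.
\end{proposition}

\begin{proof}
The closure $Y \subset \p^3$ of $X$ is smooth along its boundary, which is a triangle of $(-1)$-curves $D_x,D_y,D_z$. Here $D_x$ is the line $x=w=0$, and similarly for the others. So $M=-1$ and $k=1$, and $e$ identifies $S/\langle\tau\rangle$ with $\p^1(\Q)$. We may assume that $D_x,D_z,D_y$ correspond to $(1,0),(1,1),(0,1)$. By Lemma~\ref{Lem:develop}, the group $\Aut(X)$ acts on $\p^1(\Q)$ through a homomorphism $\rho$ to $\PGL_2(\Z)$, where automorphisms that reverse the orientation have determinant $-1$.

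The function $y$ extends to a morphism $Y \to \p^1$, and $D_y$ is the only boundary divisor on which it is non-constant. Hence $\sigma_x$ fixes $D_y$, and likewise $D_z$. It does not fix $D_x$, because $x$ is regular along $D_x$ while $yz$ has a pole there. So $\rho(\sigma_x),\rho(\sigma_y),\rho(\sigma_z)$ are the reflections in the sides of an ideal triangle of the Farey tessellation. These reflections generate a free product that acts simply transitively on the triangles of the tessellation.

Each automorphism is thus uniquely of the form $\gamma \circ \alpha$, where $\alpha$ permutes $D_x,D_y,D_z$. By Lemma~\ref{Lem:equal}, $\alpha$ extends to $Y$. It preserves the hyperplane section $B$, so it is affine linear. Up to a permutation of the coordinates, it is given by $(\lambda_1x+\mu_1,\lambda_2y+\mu_2,\lambda_3z+\mu_3)$. Comparing the terms of degree $\geq 2$ in \eqref{eq:markov}, we find $\mu_i=0$ and $\lambda_i^2=\lambda_1\lambda_2\lambda_3$ for all $i$. This forces $\lambda_1\lambda_2\lambda_3=1$, so $\alpha \in A$. In particular, the kernel of $\rho$ is contained in $A$.
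\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:surfaces}]
If $X$ has an $\A^1$-fibration, then $(i)$ holds by Theorem~\ref{Thm:Giz} and Proposition~\ref{Prop:unique}. If it has none, then by Lemma~\ref{Lem:kernel} and Propositions~\ref{Prop:essential} and~\ref{Prop:cycle}, either $(i)$ holds or $X$ is one of the surfaces in $(ii)$. For the torus we have $\pi_0\Aut(X)=\GL_2(\Z)$. For a cubic of Markov type, $\Aut(X)$ is countable, hence discrete, and contains $\Gamma$ with finite index. Both $\GL_2(\Z)$ and $\Gamma$ contain a free group of rank $2$ with finite index, so they are not virtually abelian.
\end{proof}

\begin{remark}\label{Rem:rank}
Let $X=\C^* \times (\A^1 \setminus \{b_1,\ldots,b_r\})$. The automorphisms $(y,t) \mapsto ((t-b_i)y,t)$ generate a group $\Z^r$ that acts faithfully on $H_1(X,\Z)$ and therefore embeds into $\pi_0\Aut(X)$.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{Cor:real}]
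We use the standard argument from Galois cohomology, see \cite{BS64}. The real forms of $X$ correspond to the anti-regular involutions of $X$, up to conjugation by $\Aut(X)$. Let $G$ be the group of all regular and anti-regular automorphisms. By \cite{PZ26}, its normal subgroup $T=\Aut^\circ(X)$ is a torus. By Theorem~\ref{Thm:surfaces}, the group $G/T$ is finitely generated and is virtually abelian or virtually free. It acts properly and cocompactly on a Euclidean space or a tree, so it has finitely many conjugacy classes of involutions. The same holds for conjugation by its subgroup $\pi_0\Aut(X)$, which has index at most $2$.

It remains to consider the anti-regular involutions that have the same image in $G/T$ as a given one $\sigma$. Up to conjugation by $T$, they are classified by $H^1(\mathrm{Gal}(\C/\R),T)$, where $T$ carries the real structure given by conjugation with $\sigma$. This set is finite.
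\end{proof}

\subsection{Counterexamples of dimension at least 3}\label{sec:counter}

Consider the polynomial
$$P_t=x^2+y^2+z^2+txyz \in \C[t][x,y,z].$$
The group $\widehat{\Gamma}=\Gamma \rtimes A$ acts on affine $3$-space over $\C[t]$ and preserves $P_t$, where now $\sigma_x(x,y,z)=(-x-tyz,y,z)$, and similarly for $\sigma_y$ and $\sigma_z$. For $t \neq 0$ and $c \in \C$, multiplication by $t$ identifies the surface $P_t=c$ with the cubic
\begin{equation}\label{eq:fiber}
x^2+y^2+z^2+xyz=t^2c.
\end{equation}
By Proposition~\ref{Prop:cubic}, the group $\widehat{\Gamma}$ maps isomorphically onto the automorphism group of this surface. The cubic \eqref{eq:fiber} is smooth unless $t^2c \in \{0,4\}$. Its invertible functions are constant, because the intersection matrix of its boundary is non-degenerate.

Fix a point $p \in \R^3$ with positive coordinates, and let
$$\Lambda_p=\{\gamma \in \widehat{\Gamma} \mid \gamma(p) \equiv p \pmod{t^2}\}.$$

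\begin{lemma}\label{Lem:realization}
For each $n \geq 3$ there is a smooth rational affine variety of dimension $n$, defined over $\R$, whose group of complex automorphisms is isomorphic to $\Lambda_p$. All its automorphisms are defined over $\R$.
\end{lemma}

\begin{proof}
We first note that a finite set $Z_0 \subset \p^1$ with at least $4$ points can be enlarged by one general real point to a set with trivial stabilizer in $\PGL_2(\C)$. Indeed, an element of the stabilizer sends three points of $Z_0$ into $Z_0$, so it belongs to a finite set that depends only on $Z_0$. It suffices to choose the new point so that no non-trivial element of this finite set fixes it or sends it into $Z_0$.

We can therefore choose a finite set $Z \subset \C^*$, stable under complex conjugation, that contains all $t \neq 0$ with $t^2P_t(p) \in \{0,4\}$, and such that $U=\A^1 \setminus Z$ has no non-trivial automorphism. Define
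$$X=\left\{(t,\xi) \in U \times \A^3 \ \middle|\ \frac{P_t(p+t^2\xi)-P_t(p)}{t^2}=0\right\},$$
where the fraction is a polynomial in $t$ and $\xi$. The fiber of $X \to U$ over $0$ is the plane $2p \cdot \xi=0$. Over $t \neq 0$, the map $\xi \mapsto p+t^2\xi$ identifies the fiber with the smooth surface $P_t=P_t(p)$. So $X$ is a smooth irreducible affine threefold. It is rational, since the equation $P_t(x,y,z)=P_t(p)$ is linear in $t$.

An element $\gamma \in \widehat{\Gamma}$ acts on the part of $X$ over $U \setminus \{0\}$ by
$$\xi \longmapsto \frac{\gamma(p+t^2\xi)-p}{t^2}.$$
If $\gamma \in \Lambda_p$, this expression is a polynomial with real coefficients, and the same holds for $\gamma^{-1}$. So $\gamma$ extends to an automorphism of $X$. Conversely, if $\gamma$ extends, then the image of the section $\xi=0$ is regular at $t=0$, which means that $\gamma \in \Lambda_p$.

Let $g \in \Aut(X)$. The fibers of $X \to U$ have only constant invertible functions, so every morphism from a fiber to $U$ is constant. Hence $g$ induces an automorphism of $U$, which is the identity. For each $t \neq 0$, the restriction of $g$ to the fiber is then given by an element of the countable group $\widehat{\Gamma}$. Some $\gamma$ occurs for infinitely many $t$, and thus $g=\gamma$. This shows that $\Aut(X)=\Lambda_p$.

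To raise the dimension by one, choose a finite set $Z' \subset \R$ with more elements than the rank of $\cO(X)^*/\C^*$, such that $U'=\A^1 \setminus Z'$ has no non-trivial automorphism. A non-constant morphism $X \to U'$ would embed $\cO(U')^*/\C^*$ into $\cO(X)^*/\C^*$, so there is none. The argument of the previous paragraph now gives $\Aut(X \times U')=\Aut(X)$, and we conclude by induction.
\end{proof}

For example, for $p=(1,2,3)$ and $\xi=(u,v,w)$, the threefold $X \subset U \times \A^3$ has the equation
$$2u+4v+6w+t(6u+3v+2w)+t^2(u^2+v^2+w^2)+t^3(3uv+2uw+vw)+t^5uvw=0.$$

Modulo $t$, the group $\widehat{\Gamma}$ acts by signed permutation matrices. Let $N \subset \widehat{\Gamma}$ be the kernel of this action, a subgroup of finite index. We define a homomorphism $\delta \colon N \to \C^3$ by
$$\gamma(p) \equiv p+t\,\delta(\gamma) \pmod{t^2}.$$
Then $\Lambda_p \cap N=\ker\delta$. Composing $\sigma_z \circ \sigma_y$ with the sign change of $y$ and $z$, we obtain an element
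\begin{equation}\label{eq:kappa}
\kappa \colon (x,y,z) \mapsto (x,\ y+txz,\ z-txy-t^2x^2z)
\end{equation}
of $N$, with $\delta(\kappa)=(0,p_1p_3,-p_1p_2) \neq 0$.

\begin{lemma}\label{Lem:free}
The group $N$ is free of finite rank $\geq 2$, and $\ker\delta$ is free of countably infinite rank.
\end{lemma}

\begin{proof}
If $\gamma \in N$ is non-trivial, then $\gamma \equiv \id+t^k\zeta \pmod{t^{k+1}}$ for some $k \geq 1$ and some non-zero polynomial map $\zeta$ of $\C^3$. It follows that $\gamma^m \equiv \id+mt^k\zeta$, so $N$ is torsion-free. By Proposition~\ref{Prop:cubic} it embeds into $\PGL_2(\Z)$ with finite index. It thus acts freely and cocompactly on the dual tree of the Farey tessellation, which proves the first claim. The normal subgroup $\ker\delta$ contains the commutator subgroup of $N$, and it has infinite index because $\delta(\kappa) \neq 0$. By Schreier's theorem, a non-trivial normal subgroup of infinite index in a free group is not finitely generated.
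\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:counter}]
The groups $\Lambda_p$ are countable, so the varieties of Lemma~\ref{Lem:realization} have discrete automorphism groups.

For $(i)$, take $p=(1,2,3)$. No non-trivial signed permutation matrix fixes $p$, so $\Lambda_p=\ker\delta$, and Lemma~\ref{Lem:free} applies.

For $(ii)$, take $p=(1,1,2)$. Since all automorphisms are defined over $\R$, the real forms correspond to the conjugacy classes of elements of order $\leq 2$ in $\Lambda_p$. Let $\omega \in A$ be the exchange of $x$ and $y$. It is the only non-trivial signed permutation that fixes $p$, so $\Lambda_p=\ker\delta \rtimes \langle\omega\rangle$. The element $\eta=\kappa\omega\kappa\omega \in N$ satisfies
$$\delta(\eta)=(0,2,-1)+(2,0,-1)=(2,2,-2),$$
and this vector is fixed by $\omega$. Hence the involutions $\omega_k=\eta^k\omega\eta^{-k}$, for $k \in \Z$, fix $p$ modulo $t^2$ and lie in $\Lambda_p$.

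Suppose that $\lambda\omega_k\lambda^{-1}=\omega_l$ for some $\lambda \in \Lambda_p$. Replacing $\lambda$ by $\lambda\omega_k$ if necessary, we may assume that $\lambda \in \ker\delta$. Then $\nu=\eta^{-l}\lambda\eta^k \in N$ commutes with $\omega$. The element $\rho(\omega)$ exchanges $(1,0)$ and $(0,1)$ and fixes $(1,1)$, so its two fixed points in $\p^1$ are rational. They are both fixed by $\rho(\nu)^2$. A matrix in $\GL_2(\Z)$ with two rational eigenlines has eigenvalues $\pm 1$, so $\rho(\nu)$ has finite order. As $\rho$ has finite kernel and $N$ is torsion-free, we get $\nu=1$. Applying $\delta$ gives $(k-l)\,\delta(\eta)=0$, and hence $k=l$. So the $\omega_k$ are pairwise non-conjugate in $\Lambda_p$.
\end{proof}

\begin{remark}\label{Rem:nonnormal}
The same group shows that Theorem~\ref{Thm:surfaces} fails for non-normal surfaces. Let $R$ be the coordinate ring of the cubic $P_1=0$, let $\mathfrak{m} \subset R$ be the ideal of the origin, and put $f=x+2y+3z$. The subalgebra $R'=\C+\C f+\mathfrak{m}^3$ has finite codimension in $R$, so it is finitely generated with normalization $R$. Thus $\Aut(\Spec R')$ is the stabilizer of $R'$ in $\widehat{\Gamma}$, and it is discrete. Its intersection with $N$ has finite index and is the kernel of the homomorphism
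$$N \to \mathfrak{m}^2/\mathfrak{m}^3, \qquad \gamma \mapsto \gamma^*f-f.$$
By \eqref{eq:kappa}, this homomorphism sends $\kappa$ to $2xz-3xy \neq 0$. As in Lemma~\ref{Lem:free}, its kernel is not finitely generated, and hence neither is $\Aut(\Spec R')$.
\end{remark}

\end{document}
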